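\documentclass[11pt]{amsart}
\usepackage{amsthm,amsmath,amssymb,amsfonts,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cEnd}{\mathcal{E}nd\,}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\Def}{\operatorname{Def}}

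\begin{document}

\title[Quantization of Poisson orbifolds]{McKay correspondence and deformation quantization of Poisson orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the formal deformations of the crossed product $\cO(X)\rtimes G$, where $G$ is any finite group of automorphisms of a smooth complex affine variety $X$. They are in bijection with the formal Poisson deformations of a smooth space that resolves the orbifold in codimension three. We deduce the Dolgushev--Etingof conjecture on symplectic orbifolds, prove that every 2-cocycle of the twisted sectors can be quantized, and find a noncommutative Poisson structure on $\C^3/\mathbb{Z}_3$ that cannot. An application to inner deformations of $A_\infty$-algebras is given.
\end{abstract}

\maketitle

\section{Introduction}

Strong homotopy algebras are the common language of deformation problems in geometry and in field theory. The model result is Kontsevich's formality theorem \cite{K}, which identifies the deformations of the algebra of functions on a manifold with formal Poisson structures. Sharapov and Skvortsov found a passage in the opposite direction. Their {\it inner deformations} turn any one-parameter family of associative algebras into a minimal $A_\infty$-algebra \cite{SScup}, and homotopy Cartan calculus carries the Hochschild cocycles along \cite{SS}. The resulting $L_\infty$-algebras supply the vertices of formal higher spin gravities \cite{SSformal} and describe slightly broken higher spin symmetry in three dimensions \cite{GSS}.

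This construction takes a family of algebras as its input, and the families needed in the applications lie outside Kontsevich's theorem. They come from crossed products
$$
A=\cO(X)\rtimes G
$$
of an algebra of functions with a finite group. Besides the invariant bivector fields, the group $HH^2(A)$ contains {\it twisted sectors}, which live on the fixed loci of codimension two, and it is these that carry the coupling constants. The deformation quantization of Poisson orbifolds is accordingly posed as an open problem in \cite{SSint, SSS}. It has two parts: (i) to find the geometric objects that classify the deformations of $A$; (ii) to decide which classes $\Pi\in HH^2(A)$ with $[\Pi,\Pi]=0$ are tangent to deformations.

Several special cases are understood. Invariant bivectors are covered by equivariant formality \cite{Dol}. Constant cocycles on a symplectic vector space give the symplectic reflection algebras \cite{EG}, and cocycles with linear coefficients were studied in \cite{HOT, SW}. The bracket on $HH^\bullet(A)$ was computed in \cite{HT1}, while the formality theorem for the cup product is known to fail on orbifolds \cite{NS}. Dolgushev and Etingof \cite{DE} conjectured that the quantized algebra of an affine symplectic orbifold has unobstructed deformations. This is known for vector spaces \cite{EG} and cotangent bundles \cite{Et}, and a smooth version was obtained for $\mathbb{Z}_2$-singularities \cite{HT2}.

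In this paper we treat an arbitrary finite group of automorphisms of a smooth complex affine variety. To such an action we attach a smooth Deligne--Mumford stack $\cY$, which is an ordinary variety when the action preserves a volume form. The main result (Theorem \ref{main}) is a bijection
$$
\{\text{deformations of } \cO(X)\rtimes G\}\;\longleftrightarrow\;\{\text{Poisson deformations of } \cY\}
$$
between equivalence classes. For the trivial group, $\cY=X$ and this is Kontsevich's classification. In general, the twisted sectors become deformations of the complex structure of $\cY$. The theorem answers (i) and turns (ii) into a question of commutative geometry. We use it to show that every class of the twisted sectors is quantizable (Theorem \ref{twisted}), that the condition $[\Pi,\Pi]=0$ does not suffice in general (Theorem \ref{counter}), and that the Dolgushev--Etingof conjecture is true (Theorem \ref{DEthm}).

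When $X/G$ has a crepant resolution that is derived equivalent to the orbifold, such a bijection is to be expected from the derived invariance of the Hochschild complex \cite{Keller, LV, Toda}. In dimension four and higher, however, crepant resolutions need not exist. Our point is that they are not needed. Deformations do not see the strata of codimension four or more, and on the complement of these strata the theorem of Bridgeland, King, and Reid \cite{BKR} always applies, once one passes to the bundle of volume elements. The depth argument behind the first statement goes back to Schlessinger \cite{Sch}, and removing codimension four is a familiar device for symplectic singularities \cite{Nam, Losev}. We compare Hochschild complexes by Keller's triangular algebra \cite{Keller}, in a form that is local on $\cY$.

Sec.~2 and 3 collect the background. The space $\cY$ is constructed in Sec.~4 and the main theorem is proved in Sec.~5. Its consequences occupy Sec.~6--8.

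\section{The Hochschild complex of an orbifold}

The ground field is $\C$. By a {\it parameter ring} we mean a complete local noetherian $\C$-algebra $(R,\fm)$ with residue field $\C$. Tensor products with $R$ and $\fm$ are $\fm$-adically completed. For a dg-Lie algebra $L$, we write $\Def_L(R)$ for the set of gauge classes of Maurer--Cartan elements $\gamma\in L^1\otimes\fm$, and $L_\gamma$ for the complex $(L\otimes R,\, d+[\gamma,\,\cdot\,])$.

\begin{definition}
A morphism $f:L\to L'$ of dg-Lie algebras is {\it admissible} if it is surjective on $H^0$, bijective on $H^1$, and injective on $H^2$. Equivalently, the cone of $f$ has no cohomology in degrees $0$ and $1$.
\end{definition}

We need the following standard variant of the Goldman--Millson theorem \cite{GM}.

\begin{lemma}\label{GM}
An admissible morphism induces bijections $\Def_L(R)\to\Def_{L'}(R)$ and isomorphisms $H^1(L_\gamma)\to H^1(L'_{f(\gamma)})$.
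\end{lemma}

\begin{proof}
Let $\gamma'$ be a Maurer--Cartan element of $L'$. Suppose that $\gamma$ satisfies both the Maurer--Cartan equation and the equation $f(\gamma)=\gamma'$ modulo $\fm^k$. The two errors form a $1$-cocycle of the cone with coefficients in $\fm^k/\fm^{k+1}$. It is a coboundary, so we can raise $k$ by adding to $\gamma$ an element of $L^1\otimes\fm^k$ and applying to $\gamma'$ a gauge transformation from $\exp (L'^0\otimes\fm^k)$. The process converges and proves surjectivity.

Next, let $e^x\cdot f(\gamma_1)=f(\gamma_2)$, where $\gamma_1\equiv\gamma_2$ and $x\equiv0$ modulo $\fm^k$. Modulo $\fm^{k+1}$, the elements $\gamma_2-\gamma_1$ and $x$ form a $0$-cocycle of the cone. It is the coboundary of a pair $y\in L^0\otimes\fm^k$, $z\in L'^{-1}\otimes\fm^k$. With a suitable choice of signs, we raise $k$ by applying $e^y$ to $\gamma_1$ and multiplying $e^x$ by $e^{-f(y)}$ on the right and by $\exp(dz+[f(\gamma_2),z])$ on the left; the last factor fixes $f(\gamma_2)$. This proves injectivity. Finally, the cone of $L_\gamma\to L'_{f(\gamma)}$ is $\fm$-adically complete, and its associated graded complex has no cohomology in degrees $0$ and $1$. The same is then true of the cone itself.
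\end{proof}

The derivatives of $\gamma$ with respect to the parameters are cocycles of $L_\gamma$. Their classes, the {\it Kodaira--Spencer classes}, are respected by morphisms and gauge transformations, and so are obstruction classes. The two are related as follows. Put $R_k=\C[t]/(t^k)$ and let $d\gamma+\frac12[\gamma,\gamma]\equiv o\,t^k$ modulo $t^{k+1}$. Differentiation in $t$ gives
\begin{equation}\label{T1}
d\dot\gamma+[\gamma,\dot\gamma]\equiv k\,o\,t^{k-1}\pmod{t^k}\,.
\end{equation}
Hence the obstruction class of $o$ vanishes as soon as the Kodaira--Spencer class lifts from $R_{k-1}$ to $R_k$. This is the $T^1$-lifting principle of Ran and Kawamata, see \cite{FM}.

For an associative algebra $A$ and a bimodule $M$, let $C(A,M)$ be the Hochschild cochain complex. The complex $C(A)=C(A,A)$ is a dg-Lie algebra under the Gerstenhaber bracket, with $p$-cochains placed in degree $p-1$. The set $\Def_{C(A)}(R)$ consists of the equivalence classes of deformations $A_R$ of $A$. We write $HH^2(A_R)$ for $H^1(C(A)_\gamma)$. When cohomology is denoted by $HH^p$, the index is always the Hochschild degree.

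From now on, $X$ is a smooth connected affine variety, $G\subset\operatorname{Aut}(X)$ is a finite group, and $A=\cO(X)\rtimes G$. The center of $A$ is $\cO(X)^G$. If $g$ is an automorphism of finite order of a smooth affine variety $W$, with graph $\Gamma_g$, then
\begin{equation}\label{sector}
\Ext^p_{W\times W}(\cO_{\Gamma_g},\cO_\Delta)\simeq\bigoplus_{F}\Gamma\big(F,\Lambda^{p-\operatorname{codim}F}T_F\otimes\det N_F\big)\,.
\end{equation}
Here $F$ runs over the components of the fixed locus $W^g$ and $N_F$ is the normal bundle. The isomorphism is natural, and $HH^p(A)$ is the $G$-invariant part of the sum of these spaces over $g\in G$, with $W=X$; see \cite{GK, ACH}. The summands with $g\neq1$ are the {\it twisted sectors}.

\begin{definition}
A {\it noncommutative Poisson structure} on the orbifold $[X/G]$ is a class $\Pi\in HH^2(A)$ such that $[\Pi,\Pi]=0$ in $HH^3(A)$. A class $\Pi$ is {\it quantizable} if it is the first-order term of a deformation of $A$ over $\C[[\hbar]]$.
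\end{definition}

Every $\Pi\in HH^2(A)$ defines a bracket $\Pi(f,f')-\Pi(f',f)$ on the center. The twisted sectors do not contribute to it, being torsion modules over $\cO(X)^G$. Thus the bracket is given by the untwisted part of $\Pi$, an invariant bivector field, and it determines this part.

\section{Formality and Poisson deformations}

Let $\cY$ be a smooth separated Deligne--Mumford stack of finite type, with coarse space $Y_0$. By a {\it chart} we mean a stack of the form
$$
\cU=\cY\times_{Y_0}U\simeq[W/\mu]\,,
$$
where $U\to Y_0$ is \'etale, $U$ and $W$ are affine, and $\mu$ is a finite group. There is a chart $\cU_0$ that covers $\cY$, possibly a disconnected one \cite[Lem.~2.2.3]{AV}. The $(k+1)$-fold fiber products $\cU_k$ of $\cU_0$ over $\cY$ are charts as well. Quasi-coherent sheaves have no higher cohomology on a chart, so their cohomology on $\cY$ is computed by the sections over $\cU_\bullet$. If $\cY$ is a variety, one can use the \v{C}ech nerve of an affine open covering, with $\mu=1$.

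Given a presheaf $\fg$ of dg-Lie algebras, we denote by $\Tot\fg$ the Thom--Sullivan totalization of $\fg(\cU_\bullet)$. It is a dg-Lie algebra, naturally quasi-isomorphic as a complex to the total \v{C}ech complex. The functor $\Tot$ is exact.

Let $\cT=\bigoplus_{p\geq0}\Lambda^pT_\cY$ be the sheaf of polyvector fields and $\cD$ the sheaf of polydifferential Hochschild cochains, both on the \'etale site. The cohomology of $\Tot\cT$ in Hochschild degree $p$ is
$$
HT^p(\cY)=\bigoplus_{i+j=p}H^i(\cY,\Lambda^jT_\cY)\,.
$$
We use the global form of Kontsevich's theorem. It is proved for varieties in \cite{Ye, VdB}. In \cite{CV} it is proved for a locally free Lie algebroid on any ringed site, which includes the tangent sheaf of $\cY$.

\begin{theorem}[\cite{K, Ye, VdB, CV}]\label{formality}
The sheaves of dg-Lie algebras $\cD$ and $\cT$ are connected by a chain of quasi-isomorphisms that induces the Hochschild--Kostant--Rosenberg isomorphism on cohomology sheaves. In particular, the dg-Lie algebras $\Tot\cD$ and $\Tot\cT$ are quasi-isomorphic.
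\end{theorem}

\begin{definition}
A {\it Poisson deformation} of $\cY$ over $R$ is a flat formal deformation $\cY_R$ together with an $R$-bilinear Poisson bivector $\pi_R$ that vanishes modulo $\fm$. Isomorphisms are required to be the identity modulo $\fm$.
\end{definition}

Put $\cT^+=\bigoplus_{p\geq1}\Lambda^pT_\cY$. Every flat deformation of a chart is trivial. Hence the Poisson deformations of $\cU$ form a groupoid equivalent to that of Maurer--Cartan elements and gauge transformations of $\cT^+(\cU)\otimes\fm$. Since $\cT^+$ has no components of negative degree, these groupoids satisfy descent \cite{Hin, FIM}, and we obtain the following.

\begin{proposition}\label{descent}
The groupoid of Maurer--Cartan elements of $\Tot\cT^+\otimes\fm$ is equivalent, naturally in $R$, to the groupoid of Poisson deformations of $\cY$ over $R$.
\end{proposition}

The cited results concern Artin rings. The general case follows by passing to the limit, since the gauge groups form a surjective tower. Applying the proposition to $R[\epsilon]/(\epsilon^2)\to R$, we identify $H^1((\Tot\cT^+)_\gamma)$ with the module $HP^2(\cY_R)$ of first-order deformations of the pair $(\cY_R,\pi_R)$. As usual \cite{GK}, this module is the second hypercohomology of the complex
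\begin{equation}\label{lich}
T\longrightarrow\Lambda^2T\longrightarrow\Lambda^3T\longrightarrow\cdots
\end{equation}
of relative polyvector fields on $\cY_R$, with differential $[\pi_R,\,\cdot\,]$ and with $T$ in degree one.

\section{McKay resolution in codimension three}

For $x\in X$, let $G_x$ be the stabilizer of $x$ and let $G_x^1\subset G_x$ consist of the elements that act on $T_xX$ with determinant one. Define
$$
Z=\big\{x\in X\;:\;\operatorname{codim}\,(T_xX)^{G^1_x}\geq4\big\}\,,\qquad X^\circ=X\setminus Z\,.
$$
Let $\tilde X\to X$ be the canonical line bundle with its zero section removed. This is a smooth affine variety and a $\C^\ast$-torsor over $X$. The group $G$ acts on it, and the stabilizer of a point over $x$ is $G^1_x$. The differential of the tautological form is a $G$-invariant volume form on $\tilde X$ of $\C^\ast$-weight one. The preimage of $Z$ in $\tilde X$ is the union of all components of codimension at least four of the fixed loci of subgroups of $G$. Therefore $Z$ is closed and has codimension at least four. We denote the preimage of $X^\circ$ by $\tilde X^\circ$.

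\begin{theorem}[\cite{BKR}]\label{BKR}
Let $G$ be a finite group of automorphisms of a smooth quasi-projective variety $M$ whose canonical bundle is locally trivial as a $G$-sheaf. Let $Y$ be the closure of the set of free orbits in the Hilbert scheme of $G$-clusters on $M$. If
$$
\dim Y\times_{M/G}Y\leq\dim M+1\,,
$$
then $Y\to M/G$ is a crepant resolution, and the structure sheaf of the universal cluster is the kernel of an equivalence $\Phi:D^b(Y)\to D^b_G(M)$.
\end{theorem}

The hypothesis holds for $M=\tilde X^\circ$. Indeed, stratify $M/G$ by the conjugacy class of the stabilizer and its tangent representation. A stratum with nontrivial stabilizer has codimension $c$ with $0<c\leq3$. The action is locally linearizable, so all fibers of $Y\to M/G$ over the stratum are isomorphic. Since $Y$ is irreducible of dimension $\dim M$, the fibers have dimension at most $c-1$. The part of the fiber product over the stratum thus has dimension at most
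$$
\dim M-c+2(c-1)\leq\dim M+1\,.
$$
Let $\tilde Y$ be the resulting resolution of $\tilde X^\circ/G$. It inherits the action of $\C^\ast$. This action is proper, because the action on $\tilde X/G$ is.

\begin{definition}
The {\it McKay resolution} of $[X/G]$ is the quotient stack $\cY=[\tilde Y/\C^\ast]$.
\end{definition}

It is a smooth separated Deligne--Mumford stack with a proper birational map $\tau:\cY\to X^\circ/G$. To describe it near $x\in X^\circ$, put $K=G_x^1$ and decompose the $G_x$-module $T_xX$ as $N\oplus V$ with $V=(T_xX)^K$. Let $S$ be the Hilbert scheme of $K$-clusters on $N$, where $\dim N\leq3$. The group $G_x/K$ acts freely on the nonzero volume elements, so linearization gives
\begin{equation}\label{local}
\cY\simeq\big[(S\times V)/(G_x/K)\big]
\end{equation}
\'etale locally over $X^\circ/G$. Such quotients of Hilbert schemes appear in \cite{IU}.

\begin{example}
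If $G_x^1=G_x$ for all $x$, for instance if $G$ preserves a volume form, then $\cY$ is a variety. It is the crepant resolution of $X^\circ/G$ by $G$-clusters. For $G=\{\pm1\}$ acting on $\C^4$, it is just $(\C^4\setminus0)/G$. At the other extreme, if all $G^1_x$ are trivial, then $\cY=[X/G]$.
\end{example}

The stack $\cY$ may still have nontrivial stabilizers. The next lemma will prevent them from contributing twisted sectors.

\begin{lemma}\label{det}
A nontrivial automorphism of a point of $\cY$ acts on the tangent space with determinant different from one.
\end{lemma}

\begin{proof}
The resolution is crepant, so $\tilde Y$ has a volume form of weight one. An element $\lambda\in\C^\ast$ that fixes a point of $\tilde Y$ therefore acts on its tangent space with determinant $\lambda^{\pm1}$. It acts trivially on the tangent line to the orbit.
\end{proof}

The direct image on $\tilde Y$ of the structure sheaf of the universal cluster is a $\C^\ast$-equivariant vector bundle $\tilde E$ of rank $|G|$. The algebra $\tilde A=\cO(\tilde X)\rtimes G$ acts on it $\cO_{\tilde Y}$-linearly. This algebra is graded by weight, and its degree zero part is $A$. Hence $\tilde E$ descends to a vector bundle $E$ on $\cY$ with an action of $A$. The center $\cO(X)^G$ acts on $E$ through $\tau^\ast$.

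\begin{proposition}\label{tilt}
\begin{itemize}
\item[(a)] For every affine variety $W$, the functor
$$
\Psi_W:D_{qc}(\cY\times W)\to D(A\otimes\cO(W))\,,\qquad \mathcal F\mapsto R\Gamma(E\otimes\mathcal F)\,,
$$
is fully faithful.
\item[(b)] The cone of the action map $A\to R\Gamma(\cY,\cEnd E)$ is $R\Gamma_Z(X,A)[1]$. Its cohomology lies in degrees $\geq3$.
\item[(c)] $H^0(\cY,\cO)=\cO(X)^G$ and $H^1(\cY,\cO)=H^2(\cY,\cO)=0$.
\end{itemize}
\end{proposition}

\begin{proof}
The functor $\Phi$ extends to the unbounded derived categories of quasi-coherent sheaves. The extension commutes with direct sums and is an equivalence on compact objects, so it is an equivalence. The functor $\tilde\Psi=R\Gamma(\tilde Y,\tilde E\otimes\,\cdot\,)$ with values in $D(\tilde A)$ is the composition of $\Phi$ with the direct image under the open embedding $\tilde X^\circ\subset\tilde X$. It is therefore fully faithful. Its left adjoint is $\tilde E^\vee\otimes^L_{\tilde A}\,\cdot\,$, and the counit of this adjunction is invertible. The unit, evaluated on $\tilde A$, is the action map $\tilde A\to R\Gamma(\tilde Y,\cEnd\tilde E)$. By the above factorization of $\tilde\Psi$, it is also the restriction map $\tilde A\to R\Gamma(\tilde X^\circ,\tilde A)$. Taking weight zero gives the first claim in (b). The second holds because $A$ is a free $\cO(X)$-module and $\operatorname{codim}Z\geq4$.

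Since $\tilde X\to X$ is a torsor, every graded $\tilde A$-module is induced from its part of weight zero. Let $\Psi=R\Gamma(\cY,E\otimes\,\cdot\,)$. It follows that the counit $E^\vee\otimes^L_A\Psi(\mathcal F)\to\mathcal F$ pulls back to the counit for $\tilde\Psi$, so it is invertible. The counit for $\Psi_W$ becomes the counit for $\Psi$ when the action of $\cO(W)$ is forgotten. This proves (a).

Let $e\in\C G$ be the averaging idempotent. Then $eE=\cO_\cY$ and $eAe\simeq\cO(X)^G$. Multiplying (b) by $e$ on both sides gives (c).
\end{proof}

\section{A formality theorem for orbifolds}

Let $W\to\cY$ be an \'etale map from an affine variety, and put $O=\cO(W)$ and $M=\Gamma(W,E)$. Then $M$ is an $A$-$O$-bimodule, finitely generated and projective over $O$. The double bar complex
$$
\hat P(W)=\bigoplus_{p,q\geq0}\Hom\big(A^{\otimes p}\otimes M\otimes O^{\otimes q},M\big)
$$
computes $\Ext^\bullet_{A\otimes O}(M,M)$. Let $P(W)\subset\hat P(W)$ be the subcomplex of cochains that, for any fixed arguments from $A$, are polydifferential operators in the remaining arguments. There are two chain maps
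$$
\alpha:C(A)\to P(W)\,,\qquad\beta:\cD(W)\to P(W)\,,
$$
given, up to sign, by
$$
(\alpha\varphi)(a_1,\ldots,a_p,m)=\varphi(a_1,\ldots,a_p)\,m\,,\quad(\beta\psi)(m,f_1,\ldots,f_q)=m\,\psi(f_1,\ldots,f_q)\,.
$$
Consider the Hochschild complex of the triangular algebra $\left(\begin{smallmatrix}A&M\\0&O\end{smallmatrix}\right)$ relative to its two diagonal idempotents. It is the direct sum of $C(A)$, $C(O)$, and $\hat P(W)[-1]$. Compositions of polydifferential operators are polydifferential, so
$$
\fg(W)=C(A)\oplus\cD(W)\oplus P(W)[-1]
$$
is a dg-Lie subalgebra. As a complex, it is the shifted cone of $\alpha-\beta$. The projections of $\fg(W)$ to $C(A)$ and to $\cD(W)$ are morphisms of dg-Lie algebras.

Polydifferential operators restrict along \'etale maps and satisfy descent. Therefore $\fg$ is a presheaf, with $C(A)$ as a constant summand, and it is defined on charts. On $\cU=[W/\mu]$ we have $\cD(\cU)=\cD(W)^\mu$ and $P(\cU)=P(W)^\mu$.

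\begin{lemma}\label{L1}
The inclusions $C(A,\End_OM)\subset P(W)\subset\hat P(W)$ are quasi-isomorphisms. Hence so is $C\big(A,\Gamma(\cU,\cEnd E)\big)\to P(\cU)$ for every chart $\cU$.
\end{lemma}

\begin{proof}
Fixing $p$, it suffices to show that the complex of all maps $M\otimes O^{\otimes\bullet}\to M$ and its polydifferential subcomplex are both resolutions of $\End_OM$. The source $M$ is a direct summand of a free $O$-module of finite rank, so we may replace it by $O$. The usual contraction $\varphi\mapsto\varphi(1,\,\cdot\,,\ldots,\,\cdot\,)$ then works for both complexes. The second claim follows by taking $\mu$-invariants.
\end{proof}

\begin{lemma}\label{L2}
For every chart $\cU$, the map $\beta:\cD(\cU)\to P(\cU)$ is a quasi-isomorphism.
\end{lemma}

\begin{proof}
Write $\cU=\cY\times_{Y_0}U=[W/\mu]$ and let $\rho:W\times W\to\cY\times W$ be the map induced by $W\to\cY$. By the Hochschild--Kostant--Rosenberg theorem, $\cD(W)$ is quasi-isomorphic to $C(O)$. Together with Lemma \ref{L1}, this identifies the effect of $\beta$ on the cohomology over $W$ with the map
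$$
\Ext^\bullet_{O\otimes O}(O,O)\longrightarrow\Ext^\bullet_{A\otimes O}(M,M)
$$
induced by the functor $M\otimes_O\,\cdot\,$. By the projection formula, this functor is $\Psi_W\circ\rho_\ast$. Proposition \ref{tilt}(a), adjunction, and flat base change give
$$
\Ext^\bullet_{A\otimes O}(M,M)\simeq\Ext^\bullet_{\cY\times W}(\rho_\ast\cO_\Delta,\rho_\ast\cO_\Delta)\simeq\Ext^\bullet_{W\times W}(\cO_{W\times_\cY W},\cO_\Delta)\,.
$$
These isomorphisms are $\mu$-equivariant, and $\beta$ is induced by the restriction map $\cO_{W\times_\cY W}\to\cO_\Delta$.

The scheme $W\times_\cY W$ is finite over $W\times W$, because $\cY$ is separated. The diagonal of $U\times_{Y_0}U$ is open and closed. Its preimage in $W\times_\cY W$ is $W\times_\cU W$, the disjoint union of the graphs $\Gamma_g$ with $g\in\mu$. The complement of this preimage has closed image in $W\times W$ disjoint from $\Delta$, so it does not contribute. Thus
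$$
H^\bullet(P(W))\simeq\bigoplus_{g\in\mu}\Ext^\bullet_{W\times W}(\cO_{\Gamma_g},\cO_\Delta)\,,
$$
and $\beta$ is an isomorphism onto the summand with $g=1$. The $g$-component of a $\mu$-invariant class is fixed by $g$. But $g$ acts on the term of (\ref{sector}) indexed by $F$ as the scalar $\det(g|N_F)$, and for $g\neq1$ this scalar differs from one by Lemma \ref{det}. Hence only the summand with $g=1$ survives in the invariants.
\end{proof}

We can now compare the two Hochschild complexes.

\begin{theorem}\label{Linf}
There is an $L_\infty$-morphism $C(A)\to\Tot\cT$ such that the induced map $HH^p(A)\to HT^p(\cY)$ is bijective for $p\leq2$ and injective for $p=3$. If $Z$ is empty, it is a quasi-isomorphism.
\end{theorem}

\begin{proof}
Consider the diagram of dg-Lie algebras
\begin{equation}\label{zigzag}
C(A)\longrightarrow\Tot C(A)\longleftarrow\Tot\fg\longrightarrow\Tot\cD\simeq\Tot\cT\,.
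\end{equation}
The first arrow is a quasi-isomorphism, since the presheaf $C(A)$ is constant. The second is surjective and its kernel is the shifted cone of $\Tot\beta$, which is acyclic by Lemma \ref{L2}. The third is surjective and its kernel is the shifted cone of $\Tot\alpha$. By Lemma \ref{L1}, this kernel is quasi-isomorphic to $C(A,Q)[-1]$, where $Q$ is the cone of the map of complexes of bimodules
$$
A\longrightarrow\Gamma(\cU_\bullet,\cEnd E)\,.
$$
By Proposition \ref{tilt}(b), the cohomology of $Q$ lies in degrees $\geq3$, and hence so does that of $C(A,Q)$. The kernel therefore has cohomology only in Hochschild degrees $\geq4$, and it is acyclic if $Z$ is empty. It remains to use the long exact sequence and to invert the quasi-isomorphisms as $L_\infty$-morphisms.
\end{proof}

In view of Proposition \ref{tilt}(c), the case $p=2$ reads
\begin{equation}\label{HH2}
HH^2(A)\simeq H^0(\cY,\Lambda^2T_\cY)\oplus H^1(\cY,T_\cY)\,,\qquad\Pi\leftrightarrow(\pi,\kappa)\,.
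\end{equation}
For $p=0$ the isomorphism is $\tau^\ast$, since $(f,\tau^\ast f,0)$ is a cocycle of $\fg$ for $f\in\cO(X)^G$. All these maps respect brackets. Comparing the double brackets $[[\Pi,f],f']$ on both sides, we see that $\pi$ induces the same bracket on $\cO(X)^G$ as $\Pi$ does. So $\pi$ is the untwisted part of $\Pi$, transported to $\cY$, and the twisted sectors correspond exactly to $H^1(\cY,T_\cY)$.

All morphisms in (\ref{zigzag}) are admissible. So is the inclusion $\Tot\cT^+\subset\Tot\cT$, because $H^1(\cY,\cO)=H^2(\cY,\cO)=0$. Lemma \ref{GM} and Proposition \ref{descent} now yield our main theorem.

\begin{theorem}\label{main}
Let $G$ be a finite group of automorphisms of a smooth connected complex affine variety $X$, and let $\cY$ be the McKay resolution. For every parameter ring $R$, the equivalence classes of deformations of $\cO(X)\rtimes G$ over $R$ are in bijection with the isomorphism classes of Poisson deformations of $\cY$ over $R$.

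The bijection is natural in $R$ and is given by (\ref{HH2}) to first order. If $A_R$ corresponds to $(\cY_R,\pi_R)$, there is an isomorphism of $R$-modules $HH^2(A_R)\simeq HP^2(\cY_R)$ that respects Kodaira--Spencer classes.
\end{theorem}

Over $\C[[\hbar]]$ the bivector of a Poisson deformation can be divided by $\hbar$. This gives a criterion for quantizability.

\begin{corollary}\label{criterion}
A class $\Pi\leftrightarrow(\pi,\kappa)$ is quantizable if and only if $\cY$ has a flat formal deformation over $\C[[\hbar]]$ with first-order class $\kappa$ to which $\pi$ extends as a Poisson bivector.
\end{corollary}

\begin{remark}
As in the smooth case, the bijection depends on the choice of a formality morphism in Theorem \ref{formality}. The argument is algebraic, and we make no claim about $C^\infty$ orbifolds.
\end{remark}

\section{Quantizable and non-quantizable structures}

We begin with the case $\pi=0$. Here no condition on $\Pi$ is needed at all.

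\begin{theorem}\label{twisted}
Every class in the twisted sectors of $HH^2(A)$ is quantizable.
\end{theorem}

\begin{proof}
By Corollary \ref{criterion}, it is enough to show that any flat deformation of $\cY$ over $R_k=\C[t]/(t^k)$ extends to $R_{k+1}$. Let $o\in H^2(\cY,T_\cY)$ be the obstruction. Equipped with the zero bivector, the deformation corresponds to a deformation of $A$. Therefore $o$ is the image of a class $o_A\in HH^3(A)$.

{\it Reduction to a local question.} Take $f\in\cO(X)^G$ vanishing on $Z$, and let $\cY_f\subset\cY$ be the locus where $f\neq0$. By Proposition \ref{tilt}(b), $R\Gamma(\cY_f,\cEnd E)\simeq A_f$. Lemmas \ref{L1} and \ref{L2} then identify $R\Gamma(\cY_f,\cD)$ with $C(A,A_f)$. The quasi-isomorphisms of Theorem \ref{formality} commute with restriction to open substacks. So the composition
$$
HH^3(A)\to HT^3(\cY)\to HT^3(\cY_f)
$$
is identified with localization at $f$. By (\ref{sector}), $o_A$ is a collection of sections of vector bundles on smooth subvarieties of codimension at most three, none of which lies in $Z$. Hence $o_A=0$ if $o$ vanishes on every $\cY_f$. In other words, it suffices to show that $o$ gives the zero section of the coherent sheaf $R^2\tau_\ast T_\cY$ on $X^\circ/G$. This can be checked \'etale locally.

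{\it Reduction to threefolds.} We use (\ref{local}) and pull the deformation back along the finite \'etale covering. This replaces $\cY$ by the base change $Y'$ of $S\times V$ to an affine variety $U'$ that is \'etale over $N/K\times V$. If $\dim N\leq2$, the fibers of $Y'\to U'$ have dimension at most one and there is nothing to prove. Let $\dim N=3$. Since $H^i(S,\cO)=0$ for $i>0$, we have
$$
H^2(Y',T_{Y'})\simeq H^2(S,T_S)\otimes\cO(V')\,,
$$
where $V'\subset U'$ is the preimage of $0\times V$. The linear coordinates on $V$ extend to the deformation, which thus becomes a family of deformations of the fibers of $Y'\to V$. The values of $o$ at the points of $V'$ are given by the obstructions for these fibers. Each fiber $S'$ is the base change of $S$ to an affine variety \'etale over $N/K$. It remains to show that deformations of $S'$ over $R_k$ extend to $R_{k+1}$.

{\it The threefold case.} The variety $S'$ has trivial canonical bundle, it has no coherent cohomology above degree two, and $H^i(S',\cO)=0$ for $i>0$. Moreover $H^2(S',\Omega^1)=0$. Indeed, Theorem \ref{Linf} for the action of $K$ on $N$ shows that $H^2(S,\Omega^1)\simeq H^2(S,\Lambda^2T_S)$ is a summand of $HH^4(\cO(N)\rtimes K)$, which is zero by (\ref{sector}). All these properties pass to a deformation $S'_j$ over $R_j$, with relative forms and vector fields. The Hodge-to-de Rham spectral sequence then gives
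$$
H^2(S'_j,T)\simeq H^2(S'_j,\Omega^2)\simeq H^4_{dR}(S'_j/R_j)\simeq H^4_{dR}(S')\otimes R_j\,.
$$
The last isomorphism is the invariance of de Rham cohomology under nilpotent thickenings. Counting dimensions in the exact sequence
$$
H^1(S'_k,T)\to H^1(S'_{k-1},T)\to H^2(S',T)\to H^2(S'_k,T)\to H^2(S'_{k-1},T)\to0\,,
$$
we find that its first map is onto. By (\ref{T1}), the obstruction vanishes.
\end{proof}

So twisted classes are always quantizable, and so are invariant Poisson bivectors on $X$. Their s0ums need not be, even when the quadratic obstruction vanishes.

\begin{theorem}\label{counter}
Let a generator of $\mathbb{Z}_3$ act on $\C^3$ by $(x,y,v)\mapsto(\zeta x,\zeta^{-1}y,v)$, where $\zeta=e^{2\pi i/3}$. The orbifold $[\C^3/\mathbb{Z}_3]$ carries a noncommutative Poisson structure that is not quantizable. Its untwisted part is
$$
\pi=xy\,(x\partial_x+y\partial_y)\wedge\partial_v\,.
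$$
In particular, the dg-Lie algebra $C(\C[x,y,v]\rtimes\mathbb{Z}_3)$ is not formal.
\end{theorem}

\begin{proof}
Here $\cY=S\times\C$, where $S$ is the minimal resolution of the surface $uw=z^3$, with $u=x^3$, $w=y^3$, $z=xy$. The dilations of $(x,y)$ lift to $S$. Hence so does the vector field $\xi=z(x\partial_x+y\partial_y)$, which has weight two and satisfies $\xi(z)=2z^2$. Recall \cite{Slo} that the versal deformation of $S$ is the simultaneous resolution of the family
$$
uw=h(z)\,,\qquad h(z)=(z-c_1)(z-c_2)(z-c_3)\,,\qquad c_1+c_2+c_3=0\,.
$$
This identifies $H^1(S,T_S)$ with the plane of triples $(c_i)$, on which the dilations act with a single weight. Choose $\kappa\in H^1(S,T_S)$ with pairwise distinct $c_i$, regard it as a class on $\cY$, and let $\Pi\leftrightarrow(\pi,\kappa)$.

We have $[\pi,\pi]=0$, since $\xi$ commutes with $\partial_v$. The class $[\xi,\kappa]\in H^1(S,T_S)$ vanishes because of its weight, so $[\pi,\kappa]=0$. Finally, $[\kappa,\kappa]$ lies in $H^2(\cY,T_\cY)=0$. By Theorem \ref{Linf}, $[\Pi,\Pi]=0$.

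Suppose that $\Pi$ is quantizable. By Corollary \ref{criterion}, $\pi$ extends to a bivector on a deformation $\cY_\hbar$ with first-order class $\kappa$. Since $H^1(\cY,\cO)=0$, the function $v$ extends to $\cY_\hbar$. Its zero locus $S_\hbar$ is a deformation of $S$ with first-order class $\kappa$. Its Hamiltonian vector field is tangent to $S_\hbar$ and reduces to $\pm\xi$ modulo $\hbar$. By versality and the vanishing of $H^1(S,\cO)$, the ring of functions on $S_\hbar$ is
$$
B=\C[u,w,z][[\hbar]]/(uw-h(z))\,,
$$
where now $(c_i)=\hbar\kappa+O(\hbar^2)$. We have thus obtained a $\C[[\hbar]]$-linear derivation $\delta$ of $B$ with $\delta(z)\equiv\pm2z^2$ modulo $\hbar$. Applying $\delta$ to the defining relation gives $h'(z)\,\delta(z)=0$ in the ring
$$
B/(u,w)=\C[[\hbar]][z]/(h)\,.
$$
This ring is free over $\C[[\hbar]]$ and the discriminant of $h$ is nonzero, so $h'(z)$ is not a zero divisor in it. Hence $\delta(z)=0$ in $B/(u,w)$. Setting $\hbar=0$, we get $z^2=0$ in $\C[z]/(z^3)$, which is false.

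In a formal dg-Lie algebra, every degree one class with $[\Pi,\Pi]=0$ is tangent to a Maurer--Cartan element. This gives the last statement.
\end{proof}

\section{Symplectic orbifolds}

Suppose now that $G$ preserves a symplectic form on $X$, with Poisson bivector $\pi$. Then $G$ preserves a volume form, so $\cY$ is a variety, which we denote by $Y$. The symplectic form extends to a regular form $\omega$ on $Y$ \cite{Beau}, and $\omega$ is nondegenerate because the resolution is crepant. Put $H=H^2(Y,\C)$. A flat deformation $Y_R$ with a relative symplectic form extending $\omega$ has a {\it period}, namely the class of this form in $H^2_{dR}(Y_R/R)=H\otimes R$.

\begin{proposition}[\cite{KV, Nam}]\label{period}
The symplectic deformations of $(Y,\omega)$ over $R$ are classified by their periods, which range over $[\omega]+H\otimes\fm$. The first-order deformations of any one of them are classified by the variation of the period in $H\otimes R$.
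\end{proposition}

We recall why the vanishing in Proposition \ref{tilt}(c) is all that this requires. The symplectic form identifies the complex (\ref{lich}) with $\Omega^{\geq1}_{Y_R/R}$. Since $H^1(Y_R,\cO)=H^2(Y_R,\cO)=0$, its second hypercohomology is $H^2_{dR}(Y_R/R)$, which is the second claim. These modules commute with base change, so by $T^1$-lifting \cite{FM} the deformation functor has a smooth hull. The period map on the hull has bijective differential and is therefore an isomorphism.

Let $c$ be a system of linear coordinates on $H$ and let $(Y_c,\pi_c)$ be the symplectic deformation over $\C[[c]]$ with period $[\omega]+c$. By Theorem \ref{main}, the Poisson deformation $(Y_c,\hbar\pi_c)$ defines a deformation $\mathcal A_{\hbar,c}$ of $A$ over $\C[[\hbar,c]]$.

Call a deformation $A_\hbar$ of $A$ over $\C[[\hbar]]$ a {\it quantization} of the symplectic orbifold if the untwisted part of its first-order term is $\pi$. The twisted part may be arbitrary. For example, a $G$-equivariant star product on $X$ gives the quantization $\cO(X)[[\hbar]]\rtimes G$. Put $\mathbb A=A_\hbar[\hbar^{-1}]$. Its Hochschild cochains are understood to be $\hbar$-adically continuous, so that $HH^2(\mathbb A)=HH^2(A_\hbar)[\hbar^{-1}]$.

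\begin{theorem}\label{DEthm}
Let $X$ be a smooth connected affine symplectic variety and $G$ a finite group of symplectic automorphisms of $X$.
\begin{itemize}
\item[(a)] Every quantization of $[X/G]$ is equivalent to $\mathcal A_{\hbar,c(\hbar)}$ for a unique series $c(\hbar)\in\hbar H[[\hbar]]$.
\item[(b)] For every quantization, the deformations of the $\C((\hbar))$-algebra $\mathbb A$ are unobstructed. More precisely, $\mathcal A_{\hbar,c(\hbar)+b}$ defines a formal deformation of $\mathbb A$ with parameter $b\in H$, and its Kodaira--Spencer map
$$
H((\hbar))\longrightarrow HH^2(\mathbb A)
$$
is bijective.
\end{itemize}
\end{theorem}

\begin{proof}
By Theorem \ref{main} and the discussion after (\ref{HH2}), quantizations correspond to the Poisson deformations of $Y$ with bivector $\hbar\pi+O(\hbar^2)$. Division by $\hbar$ identifies these with the symplectic deformations of $Y$ over $\C[[\hbar]]$. Part (a) now follows from Proposition \ref{period}.

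For (b), write the Poisson deformation corresponding to $A_\hbar$ as $(Y_\hbar,\hbar\pi')$. Multiplication by $\hbar^{p-1}$ on $\Lambda^pT$ is a chain map from the complex (\ref{lich}) for $\pi'$ to the complex (\ref{lich}) for $\hbar\pi'$. It is injective, and its cokernel is annihilated by a power of $\hbar$. On first-order deformations it multiplies the bivector by $\hbar$. By Proposition \ref{period}, the Kodaira--Spencer map of the family $(Y_{c(\hbar)+b},\pi_{c(\hbar)+b})$ at $b=0$ is an isomorphism from $H[[\hbar]]$ onto the second hypercohomology of the first complex. Hence the Kodaira--Spencer map of $(Y_{c(\hbar)+b},\hbar\pi_{c(\hbar)+b})$ becomes an isomorphism after $\hbar$ is inverted. The last statement of Theorem \ref{main} transfers this to the family $\mathcal A_{\hbar,c(\hbar)+b}$. A family over a formal disc with bijective Kodaira--Spencer map is versal, so there are no obstructions.
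\end{proof}

For the quantizations that come from equivariant star products, part (b) is the conjecture of Dolgushev and Etingof. They showed in \cite{DE} that $HH^2(\mathbb A)$ is then the second Chen--Ruan cohomology of $X/G$ with coefficients in $\C((\hbar))$.

\section{An application to inner deformations}

We return to the construction that motivated the problem. Let $B_t$ be a formal one-parameter deformation of an associative algebra $B$ over a field of characteristic zero, with first-order cocycle $\varphi$. Adjoin a central element $\varepsilon$ of degree one with $\varepsilon^2=0$, and put $d=\partial/\partial\varepsilon$. This makes $B_t\oplus B_t\varepsilon$ a family of dg-algebras. As shown in \cite{SScup} and \cite[Sec.~8]{SS}, the inner deformation generated by the cup product of $d$ with the $t$-derivative of the multiplication is a family of minimal $A_\infty$-structures. At $t=0$ it has the form
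\begin{equation}\label{inner}
\bar m=m_2+s\,m_3+O(s^2)\,,\qquad m_3(a_0,a_1,a_2)=\pm\,da_0\cdot\varphi(a_1,a_2)\,,
\end{equation}
where $m_2$ is the product of $B\oplus B\varepsilon$. Its symmetrization defines formally consistent field equations for a one-form and a zero-form with values in $B$, and $m_3$ gives their cubic vertex. To complete a given vertex to all orders, it is therefore enough to integrate the cocycle $\varphi$.

\begin{corollary}
An $A_\infty$-structure (\ref{inner}) with prescribed Hochschild $2$-cocycle $\varphi$ exists in each of the following cases:
\begin{itemize}
\item[(a)] $B=\cO(X)\rtimes G$ and the class of $\varphi$ meets the criterion of Corollary \ref{criterion}; for example, it lies in the twisted sectors;
\item[(b)] $B=\mathbb A$ is obtained from a quantization of an affine symplectic orbifold, and $\varphi$ is any continuous $2$-cocycle.
\end{itemize}
\end{corollary}

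\begin{proof}
Corollary \ref{criterion} with Theorem \ref{twisted} in case (a), and Theorem \ref{DEthm} in case (b), provide a family $B_t$ whose first-order cocycle is cohomologous to $\varphi$. A gauge transformation makes this cocycle equal to $\varphi$.
\end{proof}

\begin{example}
Let $X=\C^2\oplus\C^2$, with $G=\mathbb{Z}_2\times\mathbb{Z}_2$ changing the signs of the two summands. This is the orbifold behind the algebra of para-bose oscillators used in \cite{GSS}. Here $Z$ is the origin, and $Y$ is the complement of the zero section in $T^\ast\mathbb P^1\times T^\ast\mathbb P^1$. Hence $H\simeq\C^2$. The two deformation parameters found in \cite{GSS} for this algebra correspond to the periods of the symplectic form over the two exceptional spheres.
\end{example}

The same description now applies to every affine symplectic orbifold. The vertices (\ref{inner}) are labeled by the second cohomology of the McKay resolution, and none of them is obstructed.

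\end{document}
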